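# Poisson–Dirichlet cluster weights in random regular NAE-SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for large $k$, throughout the condensation regime of random regular $k$-NAE-SAT, the relative sizes of the solution clusters converge to the Poisson–Dirichlet law with the predicted parameter. This proves, for this model, the 2007 conjecture of Krzakala, Montanari, Ricci-Tersenghi, Semerjian and Zdeborová. We also determine the random local limit of the uniform measure on solutions, as conjectured by Sly and Sohn. The model is not perturbed. Both results follow from a rigidity theorem for point processes that are invariant under rewiring clauses.

## 1. Introduction

An instance of random $d$-regular $k$-NAE-SAT has $n$ variables with $d$ half-edges each, and $\alpha n$ clauses with $k$ *slots* each, where $\alpha=d/k$. Half-edges are matched to slots uniformly at random, and each slot $e$ receives an independent uniform sign $J_e$. An assignment $\sigma\in\{\pm1\}^n$ gives the slot $e$, occupied by the variable $v(e)$, the literal value $s_e(\sigma)=J_e\sigma_{v(e)}$. It is a *solution* if no clause has all its literal values equal. Let $Z$ be the number of solutions.

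For $0<\lambda<1$, the Poisson–Dirichlet law $\mathrm{PD}(\lambda)$ is obtained by ranking the points of a Poisson process of intensity $\lambda w^{-1-\lambda}dw$ on $(0,\infty)$ and dividing by their sum. Krzakala et al. [7] predicted this law for the cluster weights of a broad class of random constraint satisfaction problems, between the condensation and satisfiability thresholds.

### Previous results

For regular NAE-SAT with large $k$, Ding, Sly and Sun [4] determined the satisfiability threshold $\alpha_{\rm sat}$. Sly, Sun and Zhang [15] determined the condensation threshold $\alpha_{\rm cond}$ and the free energy $s^\star$. Their formula involves a parameter $\lambda=\lambda^\star(\alpha,k)\in(0,1)$ and a fixed point $\dot\mu_\lambda$ of the one-step replica symmetry breaking (1RSB) recursion; see [14, §1.3] for the definitions.

Nam, Sly and Sohn [8, 9] proved that $Z$ is of order
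$$b_n=e^{ns^\star}n^{-1/(2\lambda)},$$
that boundedly many clusters carry most solutions, and that the absolute overlap concentrates on two values. They left the law of the weights open.

Sly and Sohn [14] found the empirical local law of a single solution. They conjectured a random local limit for the uniform measure on solutions, and noted that the Poisson–Dirichlet conjecture was open for every random constraint satisfaction problem in the 1RSB class.

Among spin glasses, a Poisson limit is known for the deepest states of the spherical pure $p$-spin model [16]. Poisson–Dirichlet weights also follow from the Ghirlanda–Guerra identities [17], which in diluted models are enforced by perturbing the Hamiltonian. Perturbations suffice for the free energy, as in the recent proof of the Mézard–Parisi formula [11]. They need not preserve the weights, which depend on the $O(1)$ terms in the logarithms of the cluster sizes.

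### New results

Throughout, $k$ exceeds a large absolute constant and $\alpha_{\rm cond}<\alpha<\alpha_{\rm sat}$. Fix any sequence with $\log n\le \ell_n\le n/k^3$. A *cluster* is a connected component of the graph that joins solutions at Hamming distance at most $\ell_n$. The conjecture is posed in [8, 14] with $\ell_n$ of order $\log n$.

List the clusters as $C_1,C_2,\dots$ in decreasing order of size, breaking ties lexicographically. The symmetry $\sigma\mapsto-\sigma$ pairs up the large clusters, so we count each pair once.

**Theorem 1.** *The sequence $(2|C_{2j}|/Z)_{j\ge1}$ converges in distribution in $\ell^1$ to $\mathrm{PD}(\lambda)$.*

*Moreover, every subsequence has a further subsequence along which $\{|C_{2j}|/b_n\}_{j\geq1}$ converges to a mixed Poisson process of intensity $\Theta\lambda w^{-1-\lambda}dw$, for some integrable random variable $\Theta>0$.*

In particular, the overlap of two independent uniform solutions converges in law to
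$$\lambda\delta_0+\tfrac{1-\lambda}{2}(\delta_q+\delta_{-q}),$$
where $q$ is the constant in (I2) below. We do not identify the law of $\Theta$, which cancels from the relative weights.

For the local limit, let $\mu$ be the law of $2p-1$ for $p\sim\dot\mu_\lambda$, and fix $r,t\ge1$. In the $(d,k)$-regular tree, take the variables within distance $2t-2$ of a root variable, together with all clauses containing them. Let $T$ consist of $r$ disjoint copies of this tree. Let $\partial$ be the set of slots of $T$ not occupied by its variables, and give the other slots independent uniform signs $J$.

For $m\in[-1,1]^\partial$ and an assignment $\sigma$ of $T$, let $\psi(\sigma;m)$ be the probability that all clauses of $T$ are satisfied when the literal values on $\partial$ are independent with means $m$. Put
$$\psi(m)=\sum_\sigma\psi(\sigma;m),\qquad \mathsf p_m=\psi(\cdot\,;m)/\psi(m).$$

**Theorem 2.** *Choose $r$ uniformly random variables and identify their neighbourhoods with $T$. The signs on $T$, together with the marginal on $T$ of the uniform measure on solutions, converge in distribution to*
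$$\Big(J,\ \sum_{j\ge1}V_j\,\frac{\mathsf p_{m^j}+\mathsf p_{-m^j}}2\Big).$$
*Here, given $J$, the $m^j$ are i.i.d. with law proportional to $\psi(m)^\lambda\mu^{\otimes\partial}(dm)$, and $(V_j)\sim\mathrm{PD}(\lambda)$ is independent of everything else.*

The case $r=1$ is the conjecture of [14, §1.5]. Indeed, summing out the outermost clauses turns $\mu$ into their $\hat\mu_\lambda$, and the Bethe formula on a tree turns the remaining factor into the weight defining their $\nu_\lambda$.

### Method

We take a limit that also records assignments violating finitely many prescribed clauses. This gives a point process of product measures, invariant under rewiring those clauses (§3). We then show that:

1. any two points have independent local statistics (§4);
2. this upgrades a first moment bound to bounds on all moments (§5.1);
3. finite moments force joint independence (§5.2);
4. joint independence determines all factorial moment measures (§6).

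Thus we never compute higher moments of the cluster count at finite $n$.

The limit is in the spirit of [2, 10]. Step 1 uses the positivity behind the interpolation method [3, 5, 13]. The idea of characterising Poisson processes by invariance comes from [6, 12]. Lemma 3 uses a counting argument of the kind in [1].

## 2. Inputs, and the shape of a large cluster

### Notation

A *type* is a vector $m\in[-1,1]^k$, and its entries are *messages*. Put
$$\phi(m)=1-\prod_i\frac{1+m_i}2-\prod_i\frac{1-m_i}2 .$$
This is the probability that independent signs with means $m$ are not all equal. Hence
$$\phi(m)\ge(1-m_im_j)/2\qquad(i\ne j).\tag{1}$$
If $\phi(m)>0$, let $\nu(m)$ be the law of these signs conditioned on not all being equal, and let $\tilde m$ be its vector of means.

Call $m$ *regular* if at least two entries differ from $1$ and at least two differ from $-1$. A regular type is determined by $\nu(m)$ among all types. To see this, note that $m$ is irregular exactly when $\nu(m)$ is a point mass adjacent to a constant vector. For regular $m$, each entry in $(-1,1)$ is read off from the ratio of masses along an edge of the cube that avoids the constant vectors. The remaining entries are read off from the support.

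The measure $\mu$ is symmetric and purely atomic, and $\mu((-1,1))\le7/2^k$ [14, Proposition 1.6 and Lemma B.4]. Its set of atoms $\mathcal A$ contains $0$. This follows from the fixed-point equation, since a variable sends the message $0$ when each of its other clauses receives both $1$ and $-1$. Define a probability measure on $\mathcal A^k$ by
$$\pi(\tau)=z^{-1}\phi(\tau)^\lambda\prod_i\mu(\tau_i),\qquad\text{where } \tfrac12\le z\le1 .$$

Let $\mathcal E\subset\{\pm1\}^k$ be the set of types having at least two entries of each sign among the first $k-1$. For large $k$,
$$\pi(\mathcal E)\ge 9/10.\tag{2}$$

The *coarsening* $\xi\in\{\pm1,\mathtt f\}^n$ of a solution is obtained by repeatedly declaring free any variable that no clause forces [14, Definition 1.5]. The other variables are *frozen*. We use the following terms.

- A slot is *forcing* if its clause contains only frozen variables and its literal value differs from all the others. Every frozen variable occupies a forcing slot.
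- A clause is *separating* if it has two frozen slots with opposite literal values.
- The *free components* are the components of the graph of free variables and non-separating clauses.
- The *size* of $\xi$ is the number of solutions that coarsen to it.

### Results used

**(I1)** [8, Theorem 1.1(a)], [9, Theorem 1.1]. For every $\varepsilon>0$ there is $K$ such that, for large $n$ and with probability at least $1-\varepsilon$, we have $K^{-1}\le Z/b_n\le K$, and $K$ coarsenings account for at least $(1-\varepsilon)Z$ solutions.

**(I2)** [9, Theorem 1.4]. There is $q\in(0,1)$ such that the overlap $n^{-1}\sigma\cdot\sigma'$ of two independent uniform solutions is within $o(1)$ of $\{0,\pm q\}$ with high probability.

**(I3)** [8, Theorem 3.22], as quoted in the proof of [14, Theorem 2.8]. Count the coarsenings with size in $[wb_n,ewb_n)$ whose densities of free variables and of forcing slots are at most $7/2^k$. The expected count has $\limsup$ at most $Cw^{-\lambda}$, with $C$ independent of $w>0$. With high probability every coarsening satisfies these density bounds [4, Proposition 2.2], [15, Lemma 3.3].

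**(I4)** [14, Lemma 2.6, Theorems 2.8 and 2.14, Appendix B]. Let $\xi$ be the coarsening of a uniform solution. With high probability, for every $j$ it has at most $n2^{-kj/4}$ free components with $j$ variables. The empirical law of neighbourhoods of any fixed depth, labelled by $\xi$, the signs and the free components meeting them, converges in probability to the law induced by the 1RSB measure on belief propagation messages of the tree. Under that measure, the messages entering a clause, written as means of literal values, have law $\pi$. Such a message is $\pm1$ exactly when another clause forces its variable.

### Large clusters

**Lemma 3.** *Let $\sigma$ be a uniform solution, with coarsening $\xi$ and cluster $C$. With high probability:*

*(a) $C$ is the set of solutions that disagree with $\xi$ on at most $2n/k^3$ frozen variables.*

*(b) There is a set $B$ of $O(\log^2n)$ variables such that, under the uniform measure on $C$, the frozen variables outside $B$ agree with $\xi$, and $B$ and the free components outside it are independent. Each of these components is uniform on the solutions of its own clauses.*

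*Proof.* Call a nonempty set $D$ of frozen variables *closed* if every clause forcing a variable of $D$ also has a non-forcing slot occupied by a variable of $D$. The set of frozen variables on which a solution disagrees with $\xi$ is empty or closed.

Rematching the non-forcing half-edges of frozen variables of equal value preserves $\xi$ and its size. So, given everything else, this matching is uniform. By (I4) and (2), there are at least $nd/4$ such half-edges of each value. If $|D|=j$, any $i$ given slots of this kind are therefore all occupied by $D$ with probability at most $(4j/n)^i$.

Let $i_v\geq1$ be the number of forcing slots of a frozen variable $v$. By (I4) and $\alpha\le2^{k-1}$, the proportion of variables with $i_v=1$ is at most
$$\alpha\cdot2k\cdot2^{1-k}\cdot7\cdot2^{-k}/z+o(1)\le 1/(50k).$$
For $j\le2n/k^3$, the conditional expected number of closed sets of size $j$ is thus at most
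$$\frac1{j!}\Big(\sum_v(4kj/n)^{i_v}\Big)^j\le\Big(e\big(\tfrac{4}{50}+16k^2j/n\big)\Big)^j\le2^{-j}.$$

Put $\ell_0=\log\log n$. By (I4), only $o(n)$ slots lie in clauses of free components with more than $\ell_0$ variables. Requiring $D$ to occupy one of these slots multiplies the bound above by $j\cdot o(1)$. Let $D^*$ be the union of all closed sets of size at most $2n/k^3$. With high probability, then, $|D^*|\le\ell_0$ and $D^*$ occupies no such slot.

In particular, no solution has more than $\ell_0$ and at most $2n/k^3$ disagreements. Since $\ell_n\le n/k^3$, the cluster $C$ is contained in the set in (a).

Conversely, take a solution in that set. Reset to $\sigma$ the variables of $D^*$ and of every free component having a clause that meets $D^*$. This changes at most $\ell_0+d\ell_0^2\le\log n$ variables and gives a solution extending $\xi$. All solutions extending $\xi$ lie in $C$, because free components can be changed one at a time and each has at most $\log n$ variables. This proves (a).

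For (b), let $B$ consist of $D^*$ and every free component with a variable that shares a clause with $D^*$. Once the frozen variables outside $D^*$ are fixed, each clause is either already satisfied, or constrains only $B$, or constrains a single other component. ∎

**Corollary 4.** *Fix $\varepsilon>0$ and $L\geq1$. With high probability the following hold for the uniform measures on all clusters $C,C'$ of size at least $\varepsilon b_n$.*

*(a) All but an $o(1)$ fraction of $L$-tuples of clauses have independent literal vectors. The empirical distribution of the single-clause marginals tends to the law of $\nu(\tau)$ with $\tau\sim\pi$.*

*(b) The overlap of independent samples from $C$ and $C'$ concentrates at $q$ if $C'=C$, at $-q$ if $C'=-C$, and at $0$ otherwise.*

*Proof.* By (I1) and Markov's inequality, every such cluster contains a solution satisfying the conclusions of Lemma 3 and (I4). Only $o(n)$ clauses are near $B$, a short cycle or a large free component. The marginals of the other clauses are computed by belief propagation in free trees. Two random clauses meet a common free component with probability $o(1)$. This gives (a).

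By Lemma 3(b), the overlap concentrates at $n^{-1}\bar\sigma_C\cdot\bar\sigma_{C'}$, where $\bar\sigma_C$ is the barycentre of $C$. By (I2), this number is within $o(1)$ of $\{0,\pm q\}$. When $C'=C$ it exceeds $1/2$, so it is $q+o(1)$. If it is $q+o(1)$ for some $C'$, then $\|\bar\sigma_C-\bar\sigma_{C'}\|^2=o(n)$, and Lemma 3(a) gives $C'=C$. The case $-q$ follows by symmetry. ∎

## 3. An invariant point process

A *state* $\gamma$ consists of types $m^\gamma_a\in[-1,1]^k$ for $a\ge1$, and weights $W^L_\gamma\ge0$ for $L\ge0$, not all zero, such that
$$W_\gamma^{L-1}=\phi(m_L^\gamma)\,W_\gamma^L .$$
The weight $W^L_\gamma$ will be the size of a cluster after the first $L$ clauses are deleted. Write $W_\gamma=W^0_\gamma$, and call $\gamma$ *alive* if $W_\gamma>0$.

Let $\mathfrak S_L$ be the group of signed permutations of the slots $[L]\times[k]$, and let $\mathfrak S=\bigcup_L\mathfrak S_L$. An element of $\mathfrak S_L$ acts on a state by permuting and negating its messages. It keeps $W^{L'}$ for $L'\ge L$, and the other weights are recomputed from the recursion.

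**Theorem 5 (rigidity).** *Let $\Gamma$ be a random nonempty countable set of states, with messages in $\mathcal A$, whose law is $\mathfrak S$-invariant. Assume:*

- **(H1)** *The count $N(w)=\#\{\gamma:W_\gamma>w\}$ satisfies $\mathbb EN(w)\le Cw^{-\lambda}$ for all $w>0$.*
- **(H2)** *In every state, each regular type $\tau$ occurs with limiting frequency $\pi(\tau)$.*
- **(H3)** *For distinct states, $L^{-1}\sum_{a\le L}\tilde m_a^\gamma\cdot\tilde m_a^{\gamma'}\to0$, omitting the finitely many undefined terms.*

*Then there is an integrable $\Theta>0$ such that, given $\Theta$ and for every $L$, the points $(W^L_\gamma,m^\gamma_1,\dots,m^\gamma_L)$ with $W_\gamma^L>0$ form a Poisson process of intensity*
$$\Theta z^{-L}\,\lambda w^{-1-\lambda}dw\otimes\mu^{\otimes kL}.$$

We prove this in §§4–6. First we construct such a process from NAE-SAT.

**The limit measure.** Let $\Sigma_L\subset\{\pm1\}^{\mathbb N\times[k]}$ be the compact set of arrays that are nonconstant on each clause $a>L$. Give mass $1/b_n$ to $s(\sigma)$ for every assignment $\sigma$ satisfying all clauses $a>L$, padding the array with a fixed nonconstant pattern. This defines a measure $\mathsf Z_n^L$ on $\Sigma_L$.

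The law of the instance is invariant under signed permutations of slots. Each point of $\Sigma_L$ is carried into $\Sigma_0$ by one of $2^{kL}$ sign changes. So (I1) shows that $\mathsf Z^L_n$ is tight.

Let $\mathsf P_{n,i}$ be the law of $s(\sigma)$ for $\sigma$ uniform in $C_i$. Put $\epsilon_{ij}=\pm1$ if $C_j=\pm C_i$, and $\epsilon_{ij}=0$ otherwise. Pass to a subsequence along which the $\mathsf Z_n^L$, $|C_i|/b_n$, $\mathsf P_{n,i}$ and $\epsilon_{ij}$ all converge jointly in law. We obtain a measure $\mathsf Z$ on $\bigcup_L\Sigma_L$, weights $U_i$, and probability measures $\mathsf P_i$. The measure $\mathsf Z$ is symmetric under $s\mapsto-s$, and its law is $\mathfrak S$-invariant.

Put $R(s,s')=\lim_L(kL)^{-1}\sum_{a\le L}s_a\cdot s'_a$. The clause labels are exchangeable, and at finite $n$ the average of $s_es'_e$ over all slots is the overlap. Therefore (I1) and Corollary 4 give, almost surely:

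- $\mathsf Z|_{\Sigma_0}=\sum_iU_i\mathsf P_i\ne0$;
- if $U_i>0$, then $\mathsf P_i$ is a product over clauses of i.i.d. copies of $\nu(\tau)$ with $\tau\sim\pi$;
- if $U_iU_j>0$, then $R=\epsilon_{ij}q$ almost everywhere for $\mathsf P_i\otimes\mathsf P_j$.

By invariance, every $g\mathsf Z$ with $g\in\mathfrak S$ has such a decomposition on $\Sigma_0$.

**Decomposition into states.** At each clause, at most two of the $2^k$ sign changes make a given array constant, or give a given state $\phi=0$. Hence:

> **(A)** Any four points of $\Sigma_L$ can be moved into $\Sigma_0$ by a common sign change. Likewise, any four states can be made alive simultaneously.

The function $R$ is $\mathfrak S$-invariant. By (A), it takes values in $\{0,\pm q\}$ almost everywhere, and the relation $R=q$ is almost everywhere transitive. Almost every point is related to a set of positive measure. So $\mathsf Z$ splits into countably many classes $\gamma$, which we regard as measures. They form antipodal pairs, and $R=0$ between classes from different pairs. Their nonzero restrictions to $\Sigma_0$ are the $U_i\mathsf P_i$.

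Put $W^L_\gamma=\gamma(\Sigma_L)$, and let $\gamma_L$ be the marginal of $\gamma|_{\Sigma_L}$ on the first $L$ clauses. Let $u,u'$ be obtained from $s,s'\in\{\pm1\}^{kL}$ by exchanging some coordinates. By (A), one sign change makes all four arrays nonconstant on every clause. On the set of arrays that this sign change makes nonconstant on every clause, $\gamma_L$ is a product of functions of single coordinates. Thus
$$\gamma_L(s)\gamma_L(s')=\gamma_L(u)\gamma_L(u').$$
So $\gamma_L$ is $W_\gamma^L$ times a product probability measure. Its means do not depend on $L$ once $W^L_\gamma>0$, and they make $\gamma$ a state.

Let $\Gamma$ contain one state from each antipodal pair, chosen by independent fair coins.

**Proposition 6.** *$\Gamma$ satisfies the hypotheses of Theorem 5.*

*Proof.* It is nonempty and invariant by construction. For alive states, $\gamma|_{\Sigma_0}=W_\gamma\bigotimes_a\nu(m^\gamma_a)$. Since $\nu$ determines regular types, (H2) follows. Integrating $R=0$ gives (H3). Both extend to all states by (A).

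Any clause of a state can be made regular by a sign change that leaves the state alive. Its messages therefore lie in $\mathcal A$.

For (H1), fix $\varepsilon>0$. By Lemma 3(a), with high probability each coarsening with size in $[\varepsilon b_n,b_n/\varepsilon]$ has all its solutions in one cluster. By (I1), the number of remaining solutions, divided by $b_n$, tends to $0$ in probability as $n\to\infty$ and then $\varepsilon\to0$. The function $u\mapsto\min(1,u/w)$ is subadditive, so (I3) and Fatou's lemma give
$$\mathbb EN(w)\le\mathbb E\sum_i\min(1,U_i/w)\le C\sum_{j\in\mathbb Z}\min(1,e^{j+1}/w)e^{-\lambda j}\le C'w^{-\lambda}.\qquad∎$$

## 4. Two states are independent

From now on, $\Gamma$ is any process satisfying the hypotheses of Theorem 5.

The average of $\phi$ over sign changes is at least $1/2$. So (H1) and invariance give, for a new constant $C$,
$$\mathbb E\,\#\{\gamma:W^L_\gamma>w\}\le C^{L+1}w^{-\lambda}.\tag{3}$$

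Let $\mathbb C_r=\mathbb E\sum_{\boldsymbol\gamma}\delta_{(\Gamma,\boldsymbol\gamma)}$ be the Campbell measure, where the sum is over $r$-tuples of distinct states. It is $\mathfrak S$-invariant. Let $\mathcal F_L$ be the σ-field of events invariant under finite permutations of the clauses $a>L$.

On the set where all $W^L_{\gamma_j}$ are positive, $\mathbb C_r$ is σ-finite on $\mathcal F_L$, by (3). De Finetti's theorem shows that the joint types $(m_a^{\gamma_j})_{j\le r}$ have a limiting empirical law $\pi_{\boldsymbol\gamma}$, and that on this set:

> **(F)** Given $\mathcal F_L$, the joint types at the clauses $a>L$ are i.i.d. with law $\pi_{\boldsymbol\gamma}$.

The law $\pi_{\boldsymbol\gamma}$ is unchanged by the action of $\mathfrak S$.

Write $\tau_*=(1,1,-1,-1,1,\dots,1)\in\{\pm1\}^{k-1}$ and $\tau^\circ=(1,\tau_*)$. Every type $(u,\tau_*)$ is regular and has $\phi=1$.

**Proposition 7.** *Almost surely, $\pi_{x,y}=\pi_x\otimes\pi_y$ for all distinct $x,y\in\Gamma$.*

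The proof occupies the rest of this section. We delete many clauses and study the states correlated with $x$. The logarithm of their total mass is at most linear in the number of deleted clauses, while correlation would make it uniformly concave.

### Step 1. Set-up

Suppose $\pi_{x,y}$ is not a product. Then there are types $\tau,\tau'$ with $\phi>0$, rationals $t_1>t_2$, and a continuous $h:[-1,1]^k\to[0,1]$ from a fixed countable dense set, such that
$$\pi_{x,y}(1_\tau\otimes h)>t_1\pi_x(\tau),\qquad \pi_{x,y}(1_{\tau'}\otimes h)<t_2\pi_x(\tau').\tag{4}$$
Let $S=S(\Gamma,x)$ be the set of $y\ne x$ satisfying (4). It obeys $S(g\Gamma,gx)=gS(\Gamma,x)$.

Let $Q$ be the restriction of $\mathbb C_1$ to $\{W_x>w\}$, normalised to be a probability measure. This is possible by (H1). If the proposition fails, then by (A) we can fix $\tau,\tau',t_1,t_2,h,w$ so that $S$ contains an alive state with positive $Q$-probability. We derive a contradiction.

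Let $\mathcal U\subset\mathcal A$ be a finite symmetric set containing $0$, $\pm1$ and the entries of $\tau,\tau'$. Put $\mathcal U_0=\mathcal U\cap[0,1)$ and $\varepsilon=1/(6|\mathcal U_0|)$. Call $c\in\mathbb N^{\mathcal U_0}$ *admissible* if $\varepsilon L\le c_u\le3\varepsilon L$ for all $u$.

For each $L$ and $c$ with $\sum_uc_u\le L$, fix a list of $L$ types $(u,\tau_*)$ in which each $u\in\mathcal U_0$ occurs $c_u$ times and all other types equal $\tau^\circ$. Let $Q_{L,c}$ be $Q$ conditioned on the first $L$ types of $x$ forming this list. By (F) and (H2), conditioning $x$ to have given regular types at clauses beyond $L'$ does not change the law of anything $\mathcal F_{L'}$-measurable.

A *cavity* is one of the first $kL$ slots together with a sign, which multiplies every message in that slot. Its *colour* is the resulting message of $x$. For admissible $c$, each colour in $\mathcal U$ has at least $\varepsilon L$ cavities. Let $\delta_u$ be the unit vector in the coordinate $|u|$, with $\delta_{\pm1}=0$. Invariance of $\mathbb C_1$ gives the following rewiring rule.

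> **(R)** Let $e_1,\dots,e_k$ be cavities in distinct slots, with colours $\mathbf u=(u_1,\dots,u_k)$ and $\phi(\mathbf u)>0$. Put $c'=c-\sum_i\delta_{u_i}$. Some $g\in\mathfrak S_L$ moves them to clause $L$ and arranges the other slots into the list for $(L-1,c')$. It maps $Q_{L,c}$ to the normalised restriction of $\mathbb C_1$ to the event that $W_x>w\phi(\mathbf u)$ and the types of $x$ begin with this list followed by $\mathbf u$. After the move, $W_y^{L-1}=W_y^L\,\phi(m^y_{e_1},\dots,m^y_{e_k})$.

### Step 2. The family $S$ grows exponentially

**Lemma 8.** *Fix $\beta\in(\lambda,1)$. There are $\kappa,C_1>0$ such that, uniformly over admissible $c$ as $L\to\infty$,*
$$Q_{L,c}\big(\#\{y\in S:W^L_y>\kappa\}\ge e^{2\kappa L}\big)\ge\kappa,\qquad Q_{L,c}\Big(\sum_\gamma(W_\gamma^L)^\beta>e^{C_1L}\Big)\to0 .$$

*Proof.* We first claim that, for distinct alive $x,y$, every pair of nonconstant $\pm1$ vectors has positive $\pi_{x,y}$-mass.

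By (F) and invariance, any joint type occurring in an alive image $g(x,y)$ has positive mass. Write a joint type as $(\zeta_1,\dots,\zeta_k)$ with $\zeta_i\in\mathcal A^2$. Then $k$ copies of it can be rewired into the $k$ types $(\zeta_i,-\zeta_i,\zeta_i,\dots,\zeta_i)$, which keep both states alive by (1). The rewiring can also be reversed. So a joint type has positive mass whenever it keeps both states alive and each of its slot values occurs, up to sign, in some type of positive mass.

By (2) and (H2), both states have a type in $\mathcal E$ at a proportion at least $4/5$ of the clauses. By (H3), the slot values $(1,1)$ and $(1,-1)$ therefore both occur, up to sign. This proves the claim.

Let $\omega=(-1,1,\dots,1)$. For some $\kappa_0>0$, with $Q$-probability at least $\kappa_0$ there is $y\in S$ with $W_y>\kappa_0$ and $\pi_{x,y}(\tau^\circ,\pm\omega)\ge\kappa_0$ for both signs. This event is $\mathcal F_0$-measurable, so it has the same probability under $Q_{L,c}$.

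Form $\lfloor L/4\rfloor$ disjoint pairs among the first $L$ clauses at which $x$ has type $\tau^\circ$. Call a pair *dangerous* for $y$ if $y$ has types $\omega$ and $-\omega$ there. By (F) and the law of large numbers, there is $\kappa_1>0$ such that, with probability at least $\kappa_0/2$, some $y\in S$ has $W_y>\kappa_0$ and at least $\kappa_1L$ dangerous pairs.

Exchanging the first slots of a pair preserves $Q_{L,c}$ and all weights $W^L$. It kills $y$ if the pair is dangerous for $y$. Apply a uniformly random set of these exchanges. A given $y$ then ends up alive with at least $\kappa_1L$ dangerous pairs with probability at most $2^{-\kappa_1L}$. Since $W_y\le W^L_y$, a union bound gives
$$Q_{L,c}\big(\#\{y\in S:W^L_y>\kappa_0\}>2^{\kappa_1L/2}\big)\ge\kappa_0/2-2^{-\kappa_1L/2}.$$
This proves the first assertion.

For the second, (3) and truncation at $u$ give $\mathbb P(\sum_\gamma(W^L_\gamma)^\beta>u^\beta)\le C^{L+1}u^{-\lambda}$, after enlarging $C$. Also, every event $\mathcal B$ depending only on $\Gamma$ satisfies
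$$Q_{L,c}(\mathcal B)\le Q(N(w)>L)+LC^{L+1}\mathbb P(\mathcal B).$$
Take $C_1$ large. ∎

### Step 3. A diffuse measure on $S$

Put $\eta=\min(1/2,\kappa/(2C_1))$ and
$$f(u)=(1+u^\beta)^\eta-1,\qquad Y^L=\sum_{y\in S}f(W^L_y),\qquad A_1=e^{\kappa L},\qquad A_2=e^{(\kappa+C_1)L}.$$
Since $f(u)\le\min(u^\beta,u^{\beta\eta})$, Lemma 8 gives, in $Q_{L,c}$-probability,
$$Y^L/A_2\to0,\qquad \max_yf(W_y^L)/A_1\to0.\tag{5}$$
It also gives $Y^L\ge f(\kappa)A_1^2$ with probability at least $\kappa$.

Let $\rho(u,\phi)=f(u\phi)/f(u)$. With $\vartheta=u^\beta/(1+u^\beta)$,
$$1-\rho(u,\phi)=\frac{1-(1-\vartheta(1-\phi^\beta))^\eta}{1-(1-\vartheta)^\eta}.$$
So $\rho$ extends continuously to $[0,\infty]\times[0,1]$. It vanishes at $\phi=0$, and $\rho\ge\phi$ because $f$ is concave.

The right side above is a power series in $1-\phi^\beta$ with nonnegative coefficients, the first of which is at least $\eta$. In turn, $1-\phi^\beta$ is a power series in $1-\phi$ with positive coefficients. Hence
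$$1-\rho(u,\phi)=\sum_{j\ge1}\alpha_j(u)(1-\phi)^j,\qquad \inf_u\alpha_j(u)>0\ \text{ for each }j.\tag{6}$$

Write $\langle\cdot\rangle$ for the average over $y\in S$, or over independent replicas $y_1,y_2,\dots$, with weights $f(W^L_y)/Y^L$. Given cavities $e_1,\dots,e_k$, abbreviate $\rho=\rho(W^L_y,\phi(m^y_{e_1},\dots,m^y_{e_k}))$. For fixed replicas, let $P_u$ be the law of their vector of messages at a uniform cavity of colour $u$. We write $P_\pm$ for $P_{\pm1}$.

We will use subsequential limits along sequences of admissible $c=c(L)$. Condition on $Y^L>A_1$, and sample an infinite i.i.d. sequence of cavities of each colour. Under $\langle\cdot\rangle$, the weight $W_y^L$ and the messages of $y$ at these cavities have a random law on the compact space $[0,\infty]\times[-1,1]^{\mathcal U\times\mathbb N}$. Let $(G,\Lambda)$ be a limit in distribution of this law and $A_1/Y^L$. Then $\mathbb P(\Lambda=0)>0$. We keep the notation $\langle\cdot\rangle$ for averages under $G$.

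In the limit, the coordinates of each colour are exchangeable. So for replicas from $G$, the empirical laws $P_u$ exist. Given these laws, $\Lambda$ and the weights of the replicas, the message vectors at different coordinates are independent with laws $P_u$.

Sampling errors vanish uniformly in $L$, so the $P_u$ are the joint limits of their finite versions. In particular, for a single replica,
$$P_-(m)=-P_+(m),\tag{7}$$
because the cavities of colour $-1$ are the negatives of those of colour $1$.

**Lemma 9.** *Almost surely, $G$ has the following property. Let $e$ be a coordinate. Let $H$ be a Borel set of message arrays with $G(H)>0$, whose indicator is unaffected by changing $m_e$, or by changing any one coordinate outside some finite set. Then $m_e$ is not almost everywhere equal to $1$ on $H$, nor to $-1$.*

*Proof.* Take distinct coordinates $e_1=e,e_2,\dots,e_k$ with colours $\mathbf u=(u,\tau_*)$. Let $\tilde m_1$ be the first entry of $\tilde m$ for the type $m=(m_{e_1},\dots,m_{e_k})$. The product $\rho\tilde m_1$, set to zero where $\phi=0$, is continuous. Let $\chi$ be a continuous function of finitely many other messages, with $|\chi|\le1$. We claim that
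$$\langle\chi\rho\tilde m_1\rangle=0\quad\text{almost surely}.\tag{8}$$

At finite $L$, the sampled cavities involved lie in distinct slots with probability $1-o(1)$. Apply (R). On $\{Y^L>A_1\}$,
$$|\langle\chi\rho\tilde m_1\rangle|\le\Big\|\sum_{y\in S}v_y\tilde m^y_L\Big\|,\qquad v_y=\frac{\chi(y)f(W_y^{L-1})}{\max(Y^{L-1},A_1)} .$$
The coefficients $v_y$ are $\mathcal F_{L-1}$-measurable, and $\sum|v_y|\le1$.

Take the second moment of the right side. Removing the conditioning on the type of $x$ at clause $L$ costs a factor $1/\pi(\mathbf u)$. After that, (F) and (H3) make the off-diagonal terms vanish. The second moment is thus at most $k\pi(\mathbf u)^{-1}\mathbb E\sum v_y^2$, which tends to zero by (5). This proves (8).

By using a countable determining class, we see that almost surely (8) holds simultaneously for all such coordinates and all bounded Borel functions $\chi$ of the other messages.

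Now suppose $m_e=1$ on $H$. Take $\chi=1_H$, with $e_2,\dots,e_k$ outside the exceptional finite set. On $H$ we have $\tilde m_1=1$ wherever $\phi>0$. So (8) forces $\phi=0$ on $H$, which means $m_{e_2}=\dots=m_{e_k}=1$ there. Varying these coordinates gives $P_+(m)=P_-(m)=1$ on $H$, contradicting (7). The case $m_e=-1$ is the same. ∎

The lemma has two consequences. First, taking $H=\{m_{e'}=1\}$ or $H=\{m_{e'}=-1\}$ gives
$$\langle1-m_em_{e'}\rangle>0\qquad(e\ne e').\tag{9}$$

Second, put $p^y=(1+m^y)/2$, and let $M=\prod_{i\le r}(p^{y_i})^{j_i}$ with all $j_i\geq1$. Then
$$P_u(M)>0\quad\text{for }G^{\otimes r}\text{-almost every }(y_1,\dots,y_r).\tag{10}$$
To prove this, use induction on $r$. Fix typical $y_1,\dots,y_{r-1}$, and choose a coordinate $e$ of colour $u$ at which their factors in $M$ are all positive. The set $H=\{y_r:P_u(M)=0\}$ is unaffected by changing any one coordinate. By exchangeability, $M$ vanishes at $e$ almost everywhere on $H$, so $m_e=-1$ there. Lemma 9 gives $G(H)=0$.

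### Step 4. The family cannot distinguish colours

**Lemma 10.** *The sequence $c(L)$ can be chosen so that, in the limit, $P_u=P_+$ for every $u\in\mathcal U$ and almost every finite tuple of replicas.*

*Proof.* Let $F(Y)=\log\frac{1+Y/A_1}{1+Y/A_2}$. For cavities $e_1,\dots,e_k$, not necessarily in distinct slots, put
$$K(e_1,\dots,e_k)=F(Y^L)-F(Y^L\langle\rho\rangle).$$
Then $0\le K\le C_1L$ and $K\le-\log\langle\rho\rangle$. Also $K\le\log2$ when $Y^L\le A_1$.

Suppose the cavities include $e$ of colour $1$ and $e'$ of colour $-1$. By (1), $\langle\rho\rangle\ge\langle1-m_em_{e'}\rangle/2$. If $e$ and $e'$ share a slot, this is at least $1/2$. Otherwise its law does not depend on the choice of $e,e'$, by invariance. By (9), applied to every subsequential limit, its reciprocal is then tight on $\{Y^L>A_1\}$. Hence
$$\mathbb E_{L,c}K=o(L),\tag{11}$$
uniformly over such cavities and over admissible $c$.

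Let $\tau_{**}$ be $\tau_*$ with its last entry removed. Let $K_{uv}$ be the average of $K$ over independent uniform cavities of colours $(u,v,\tau_{**})$. This type is regular and has $\phi=1$. Put
$$\Phi(c)=\mathbb E_{L-1,c}F(Y^{L-1}),$$
using the same function $F$. Two sampled cavities share a slot with probability $O(1/L)$. So (R) and (11) give
$$\mathbb E_{L,c}K_{uv}=\mathbb E_{L,c}F(Y^L)-\Phi(c-\delta_u-\delta_v)+o(1).\tag{12}$$

Put $\Delta_u=K_{uu}-2K_{u+}+K_{++}$ and $\partial_u(c)=\Phi(c)-\Phi(c-\delta_u)$. By (11) and (12),
$$\partial_u(c)=o(L),\qquad \mathbb E_{L,c}\Delta_u=\partial_u(c-\delta_u)-\partial_u(c)+o(1).$$
Average over all $c$ with entries in $[2\varepsilon L,3\varepsilon L]$. The differences telescope, so the average of $\mathbb E_{L,c}\Delta_u$ is $o(1)$. We can therefore choose $c(L)$ with
$$\sum_{u\in\mathcal U}\mathbb E_{L,c}\Delta_u\le o(1).\tag{13}$$

Next, expand the logarithms:
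$$K=\sum_{r\ge1}\frac{a_r}r\langle1-\rho\rangle^r,\qquad a_r=\Big(\frac{Y^L}{A_1+Y^L}\Big)^r-\Big(\frac{Y^L}{A_2+Y^L}\Big)^r\ge0 .$$
Insert (6) and $1-\phi=\prod_lp_{e_l}+\prod_l(1-p_{e_l})$. This writes $K$ as a nonnegative mixture of products $\prod_{l\le k}M(e_l)$, where $M$ is a monomial in the quantities $p^{y_i}$ and $1-p^{y_i}$. Consequently $\Delta_u$ is the same mixture of the nonnegative terms
$$\big(P_u(M)-P_+(M)\big)^2\,P_+(M)^{k-4}P_-(M)^2.\tag{14}$$

Consider $M=\prod_{i\le r}(p^{y_i})^{j_i}$. The replica average of (14) enters $\Delta_u$ with coefficient at least $(a_r/r)\prod_i\inf\alpha_{j_i}$. By (5), $a_r\ge2^{-r}-o(1)$ in probability on $\{Y^L>A_1\}$.

So (13) shows that (14) vanishes almost surely in the limit. By (10), $P_u(M)=P_+(M)$. These monomials, taken over all subsets of the replicas, determine the laws $P_u$. ∎

### Step 5. The contradiction

Use the sequence $c(L)$ from Lemma 10. For distinct coordinates $e_1,\dots,e_k$ of the limit, we have $\langle\rho\rangle>0$ by (1) and (9). Define
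$$I=\mathbb E\Big[\frac{\langle\rho\, h(m_{e_1},\dots,m_{e_k})\rangle}{\langle\rho\rangle}\Big(1-\frac\Lambda{\langle\rho\rangle}\Big)_+\Big],\qquad I_0=\mathbb E\Big(1-\frac\Lambda{\langle\rho\rangle}\Big)_+ .$$
Then $I_0\ge\mathbb P(\Lambda=0)>0$. Writing the mixed moments of $(\Lambda,\langle\rho\rangle,\langle\rho h\rangle)$ in terms of replicas and applying Lemma 10, we see that they do not depend on the colours of $e_1,\dots,e_k$. Hence neither do $I$ and $I_0$.

Take the colours to be $\tau$, and apply (R) at finite $L$. The coefficients
$$v_y=\frac{f(W_y^{L-1})}{Y^{L-1}}\Big(1-\frac{A_1}{Y^{L-1}}\Big)_+,\qquad y\in S,$$
are $\mathcal F_{L-1}$-measurable and vanish unless $Y^L>A_1$. By (F) and (4),
$$\mathbb E\sum_yv_yh(m^y_L)\ge t_1\,\mathbb E\sum_yv_y.$$
In the limit this gives $I\ge t_1I_0$. Taking the colours to be $\tau'$ gives $I\le t_2I_0$. This is impossible because $t_1>t_2$, and Proposition 7 is proved. ∎

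## 5. Moments and joint independence

Let $\theta=(0,0,1,\dots,1)$, and let $\theta'$ be $\theta$ with its last entry negated. Both types are regular, and
$$\phi(\theta)=\tfrac34,\qquad\phi(\theta')=1,\qquad\pi(\theta)=(\tfrac34)^\lambda\pi(\theta').$$
Let $g_0\in\mathfrak S_1$ negate the last slot of clause $1$. It exchanges $\theta$ and $\theta'$, preserves $\mathcal E$, and fixes the all-zero type.

### 5.1 All moments

**Lemma 11.** *Let $X(w)=w^\lambda N(w)$ and $w_j=(3/4)^j$. Then $X(w_j)$ converges almost surely to an integrable, $\mathfrak S$-invariant random variable $\Theta$. On each event $\{\Theta\le K\}$, every $N(w)$ has all moments, and the convergence holds in every $L^r$.*

*Proof.* For a list $\boldsymbol\tau$ of $L$ regular types in $\mathcal A^k$, let $N_{\boldsymbol\tau}(w)$ count the states with $W_\gamma>w$ whose first $L$ types are $\boldsymbol\tau$. Put $\pi(\boldsymbol\tau)=\prod_a\pi(\tau_a)$ and $X_{\boldsymbol\tau}(w)=w^\lambda N_{\boldsymbol\tau}(w)/\pi(\boldsymbol\tau)$.

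Condition on the events of $\Gamma$ that are invariant under clause permutations. By (F), (H2) and Proposition 7, $N_{\boldsymbol\tau}$ has conditional mean $\pi(\boldsymbol\tau)N$ and conditional variance at most $N$. It also differs from that mean by at most $N$. So for every $\mathfrak S$-invariant event $\mathcal I$ and every $r\ge2$,
$$\mathbb E\big[1_{\mathcal I}|X_{\boldsymbol\tau}(w)-X(w)|^r\big]\le C_{r,\boldsymbol\tau}\,w^\lambda\,\mathbb E\big[1_{\mathcal I}X(w)^{r-1}\big].\tag{15}$$

We have the exact identities
$$X_\theta(w_{j+1})=X_{\theta'}(w_j)\circ g_0,\qquad X_{\mathbf0}(w)\circ g=X_{\mathbf0}(w),\tag{16}$$
where $g\in\mathfrak S_L$ and $\mathbf0$ is the list of $L$ all-zero types. Combining (15), (16) and invariance gives
$$\big\|1_{\mathcal I}(X(w_{j+1})-X(w_j))\big\|_r\le C_r\,w_j^{\lambda/r}\sup_i\mathbb E\big[1_{\mathcal I}X(w_i)^{r-1}\big]^{1/r}.\tag{17}$$

First take $r=2$ and let $\mathcal I$ be the whole space. By (H1), the right side of (17) is summable. So the limit $\Theta$ exists and is integrable. By (15) and the second identity in (16), it is invariant.

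Now take $\mathcal I=\{\Theta\le K\}$. If the supremum in (17) is finite, summing over $j$ gives $\|1_{\mathcal I}(X(w_j)-\Theta)\|_r=O(w_j^{\lambda/r})$. Since $\Theta$ is bounded on $\mathcal I$, the supremum is then finite for $r+1$ as well. Induction finishes the proof. ∎

### 5.2 All tuples

**Proposition 12.** *Almost surely, $\pi_{\boldsymbol\gamma}=\bigotimes_j\pi_{\gamma_j}$ for every tuple of distinct states.*

*Proof.* Let $r\ge3$, and assume the statement for shorter tuples. Write an $r$-tuple as $(\mathbf x,y)$, and put $p=1-\pi(\mathcal E)\le1/10$. For any set $B$ of types,
$$\pi_{\mathbf x,y}(\mathcal E^{r-1}\times B)\ge\big((1-p)^{r-1}-p^{r-2}\big)\pi_y(B),\tag{18}$$
and the factor in brackets is positive. To see (18), apply inclusion–exclusion to the events that the type of $x_j$ lies outside $\mathcal E$. Every term except the last factorises by induction. The last term and its factorised value both lie in $[0,p^{r-2}\pi_y(B)]$.

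We first treat alive tuples. Fix a joint type $\boldsymbol\tau$ for $\mathbf x$, a type $\tau$ for $y$, and $\varepsilon>0$. Let $S(\mathbf x)$ be the set of states $y$ outside $\mathbf x$ with
$$|\pi_{\mathbf x,y}(\boldsymbol\tau,\tau)-\pi_{\mathbf x}(\boldsymbol\tau)\pi_y(\tau)|>\varepsilon .$$
By Proposition 7, the sequences $(1\{m^y_a=\tau\}-\pi_y(\tau))_a$ are pairwise orthogonal under averaging over $a$. Bessel's inequality gives $|S(\mathbf x)|\le\varepsilon^{-2}$.

By Lemma 11, for any $K$ and $w>0$, the following measure is therefore finite:
$$\mathfrak m=\mathbb E\Big[1_{\{\Theta\le K\}}\sum_{\mathbf x:\ \min_jW_{x_j}>w}\ \ \sum_{y\in S(\mathbf x):\ W_y>0}\delta_{(W_y,\,\pi_{\mathbf x,y})}\Big].$$

Suppose that at clause $1$ every $x_j$ has a type in $\mathcal E$ and $y$ has type $\theta$. Then $g_0$ preserves the weights of the $x_j$ and multiplies $W_y$ by $4/3$. So invariance and (F) give, for every bounded measurable $\Psi$,
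$$\int\Psi(\tfrac43u,\varpi)\,\varpi(\mathcal E^{r-1}\times\{\theta\})\,\mathfrak m(du,d\varpi)=\int\Psi(u,\varpi)\,\varpi(\mathcal E^{r-1}\times\{\theta'\})\,\mathfrak m(du,d\varpi).$$

Taking $\Psi$ to depend only on $\varpi$ shows that the two densities agree $\mathfrak m$-almost everywhere. The finite measure $\varpi(\mathcal E^{r-1}\times\{\theta\})\,\mathfrak m$ is thus invariant under $u\mapsto\frac43u$ on $(0,\infty)$, so it is zero. Its density is positive by (18), so $\mathfrak m=0$. This proves the statement for alive tuples.

Now take a general tuple. By (18), some joint type in $\mathcal E^r$ occurs at infinitely many clauses. Only finitely many clauses have $\phi=0$ for some member of the tuple. For each of these, exchange its $k$ slots with the last slots of $k$ clauses of that joint type, and then negate one of its slots. This makes the tuple alive without changing its empirical law, so the alive case applies by invariance. ∎

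## 6. Proofs of the theorems

**Proof of Theorem 5.** Let $\chi\ge0$ be a bounded measurable function with bounded support. Define a measure on $(0,\infty)^r$ by
$$M_r(B)=\mathbb E\Big[\chi(\Theta)\sum_{\boldsymbol\gamma}1\{(W_{\gamma_1},\dots,W_{\gamma_r})\in B\}\Big],$$
where the sum is over tuples of distinct states. It is a Radon measure by Lemma 11.

Apply $g_0$ to the event that, at clause $1$, the state $\gamma_j$ has type $\theta$ and the other states have the all-zero type. By (F), (H2) and Proposition 12, dilating the $j$-th coordinate of $B$ by $4/3$ multiplies $M_r(B)$ by $(4/3)^{-\lambda}$. The type $(0,0,0,1,\dots,1)$ gives the same conclusion with $8/7$ in place of $4/3$.

These two numbers generate a dense subgroup of $(0,\infty)$. So $\prod_ju_j^\lambda\,M_r(du)$ is a multiple of Haar measure, that is,
$$M_r(du)=c_r\prod_j\lambda u_j^{-1-\lambda}du_j .$$
Evaluating this on $(w_i,\infty)^r$ and letting $i\to\infty$, Lemma 11 gives $c_r=\mathbb E[\chi(\Theta)\Theta^r]$.

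Next define $M_r^L(B,\zeta)$ in the same way, using the weights $W^L$ and requiring the first $kL$ messages of $\gamma_j$ to be $\zeta^j\in\mathcal A^{kL}$. Require in addition that all $r$ states have type $\tau^\circ$ at the next $kL$ clauses. This multiplies the mass by $\pi(\tau^\circ)^{rkL}$.

Exchange the first $kL$ slots with the first slots of those $kL$ clauses. Then change signs so that the first $L$ clauses have type $\tau^\circ$. Every clause involved now has $\phi=1$, so the new weight $W$ equals the old weight $W^L$. Invariance gives
$$M^L_r(B,\zeta)\,\pi(\tau^\circ)^{rkL}=M_r(B)\,\pi(\tau^\circ)^{rL}\prod_{j,e}\pi(\zeta_e^j,\tau_*).$$
Since $\pi(u,\tau_*)=\mu(u)\mu(1)^{k-1}/z$, this becomes
$$M_r^L(B,\zeta)=M_r(B)\,z^{-rL}\prod_{j,e}\mu(\zeta^j_e).$$

As $\chi$ is arbitrary, the factorial moment measures given $\Theta$ are those of the stated Poisson process. Poisson laws are determined by their moments, so this is the conditional law. Finally, $\Theta>0$ because $\Gamma$ is nonempty. ∎

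**Proof of Theorem 1.** Take any subsequential limit as in §3. The positive $U_i$ are the weights of the alive states of $\Gamma$, each listed twice, and $Z/b_n$ converges jointly with them to $\sum_iU_i$.

Proposition 6 and Theorem 5 with $L=0$ give the mixed Poisson limit. Changing $\Theta$ only rescales all the points, so the normalised weights have law $\mathrm{PD}(\lambda)$. This law does not depend on the subsequence, so the full sequence converges. The convergence holds in $\ell^1$ because the limiting weights sum to one. ∎

The overlap law stated after Theorem 1 follows from Corollary 4(b) and the identity $\mathbb E\sum_jV_j^2=1-\lambda$ for $(V_j)\sim\mathrm{PD}(\lambda)$.

**Proof of Theorem 2.** The proposed limit is consistent under discarding copies of the tree. So we may assume that $k$ divides $r$, and hence that $|\partial|=kL$ for some integer $L$.

With probability $1-o(1)$, the neighbourhoods of the $r$ variables form a copy of $T$. Reveal this copy and its signs $J$, but not the variables or signs on $\partial$. The remaining half-edges are still uniformly matched, and the remaining signs are independent and uniform.

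Remove the variables and clauses of $T$, and regard $\partial$ as the slots of $L$ new clauses, numbered $1,\dots,L$. The result is exactly a random regular instance on $n'=n-O(1)$ variables, independent of $J$.

The marginal on $T$ of the uniform measure on solutions of the original instance is proportional to
$$\int\psi(\sigma;s_\partial)\,\mathsf Z^L_{n'}(ds).$$
Along a subsequence as in §3, this converges in law, jointly with $J$, to
$$\sum_{\gamma\in\Gamma}W^L_\gamma\,\psi(m^\gamma)\big(\mathsf p_{m^\gamma}(\sigma)+\mathsf p_{-m^\gamma}(\sigma)\big),$$
where $m^\gamma$ denotes the first $kL$ messages of $\gamma$.

Condition on $\Theta$ and $J$. By Theorem 5 and the mapping theorem, the points $(W_\gamma^L\psi(m^\gamma),m^\gamma)$ with positive first coordinate form a Poisson process of intensity proportional to
$$w^{-1-\lambda}dw\otimes\psi(m)^\lambda\mu^{\otimes\partial}(dm).$$
Their normalised weights therefore have law $\mathrm{PD}(\lambda)$. Their marks are i.i.d. with the stated law and independent of the weights. The total mass is positive and finite, so normalisation passes to the limit. The limit does not depend on the subsequence, which completes the proof. ∎
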